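\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\Pr}{{\mathbb P}}
\newcommand{\Hb}{{\mathbb H}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\hG}{\widehat G}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{Harmonic measure of maximal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a non-elementary random walk with finite first moment on a hyperbolic group, we prove that the fundamental inequality $h\le lv$ is an equality exactly when the harmonic measure has a bounded density with respect to the Hausdorff measure. For admissible walks, we find the critical exponential moment for a lower bound on the density. The results come from estimates of the Green function which hold for proper actions with a contracting element. We deduce the singularity conjecture for all discrete groups of isometries of real hyperbolic spaces. We also construct a finitely supported walk with $h=lv>0$ for a word metric on a hyperbolic group which is not virtually free.
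\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a countable group acting properly by isometries on a geodesic space $(X,d)$, for instance on its Cayley graph. Fix $o\in X$ and put $|x|=d(o,xo)$. For a probability measure $\mu$ on $\G$ with finite first moment $\sum\mu(x)|x|$, the entropy, the drift and the logarithmic volume growth are
$$
h=\lim_{n\to\infty}\frac{H(\mu^{*n})}{n},\quad
l=\lim_{n\to\infty}\frac1n\sum_x|x|\mu^{*n}(x),\quad
v=\limsup_{T\to\infty}\frac{\log\#\{|x|\le T\}}{T},
$$
where $H$ is the Shannon entropy. We always assume that $v<\infty$. Then $H(\mu)<\infty$, and the fundamental inequality $h\le lv$ of Guivarc'h holds \cite{Gui}. The problem of understanding the equality goes back to Vershik \cite{Ver}.

Suppose first that $\G$ is a hyperbolic group with a word metric. Its boundary, with a visual metric of parameter $\varepsilon$, has dimension $D=v/\varepsilon$ and carries the finite Hausdorff measure $\Hc^D$ \cite{Coo}. It also carries the harmonic measure $\nu$, the law of the limit of the random walk. We say that $\mu$ is admissible if every element of $\G$ is a product of elements of its support. For finitely supported admissible $\mu$, Tanaka proved that $h=lv$ if and only if $\nu\asymp\Hc^D$ \cite[Theorem 1.1]{Tan1}. We characterise the equality in the whole range where the drift is finite.

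\begin{theorem}\label{thm1}
Let $\G$ be a hyperbolic group with a word metric, and $\mu$ a probability measure with finite first moment whose support generates a non-elementary subgroup.
\begin{itemize}
\item[(1)] If $h=lv$, then $\nu\le C\Hc^D$ for a constant $C$. If $h<lv$, then $\nu$ and $\Hc^D$ are mutually singular.
\item[(2)] If $\mu$ is admissible, then $h=lv$ if and only if $\nu$ and $\Hc^D$ are mutually absolutely continuous.
\item[(3)] If $\mu$ is admissible and
\begin{equation}\label{moment}
\sum_{x\in\G}\mu(x)|x|e^{v|x|}<\infty,
\end{equation}
then $h=lv$ if and only if $\nu\asymp\Hc^D$.
\end{itemize}
\end{theorem}

The proof is completed in Section \ref{HM}. Both moment conditions are sharp in the following sense. Part (3) fails if the exponent $v$ in (\ref{moment}) is replaced by any smaller one (Proposition \ref{ex1}). Since $\dim_H\nu=h/(\varepsilon l)$ \cite{Tan2}, part (1) says that a harmonic measure of maximal dimension is absolutely continuous; this fails if only the moments of order less than one are finite (Proposition \ref{ex2}).

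Tanaka's theorem was preceded by those of Ledrappier for free groups \cite{Led} and of Blach\`ere, Ha\"issinsky and Mathieu for symmetric measures \cite{BHM}. It extends to superexponential moments by the work of Gou\"ezel \cite{Gou}. Versions for relatively hyperbolic groups, again with superexponential moments, are due to Gekhtman and Tiozzo \cite{GT}, Dussaule and Gekhtman \cite{DG}, and Kim and Zimmer \cite{KZ}. These works rely on Ancona inequalities, which can fail already for exponential tails \cite{Gou}. The walks with absolutely continuous harmonic measure constructed by Connell and Muchnik \cite{CM}, and by Eskin and Rafi on mapping class groups \cite{ER}, come with weaker moment bounds. Forghani and Kaimanovich raised the question whether $h=lv$ implies absolute continuity under a first moment, and whether a walk and its reflection can differ in this respect \cite{FK}. Theorem \ref{thm1} answers both, since reflection preserves $h$ and $l$.

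We deduce Theorem \ref{thm1} from a statement on the Green function $G(x,y)=\sum_{n\ge0}\mu^{*n}(x^{-1}y)$, which needs neither a boundary nor hyperbolicity. Non-elementary measures are defined through contracting elements in Definition \ref{def}. The setting includes proper actions on hyperbolic spaces, relatively hyperbolic groups with word metrics, rank one CAT(0) groups, and mapping class groups acting on Teichm\"uller spaces.

\begin{theorem}\label{thm2}
Let $\G$ act properly on a geodesic space with $v<\infty$, and let $\mu$ be non-elementary with finite first moment.
\begin{itemize}
\item[(1)] We have $h=lv$ if and only if $G(1,x)\le Ce^{-v|x|}$ for some $C$ and all $x\in\G$.
\item[(2)] If $\mu$ is admissible and satisfies {\rm(\ref{moment})}, then $h=lv$ if and only if $G(1,x)\asymp e^{-v|x|}$.
\end{itemize}
\end{theorem}

This is proved in Section \ref{GF}. We replace the Ancona inequality by a maximal inequality which holds at a stationary set of times, and we exploit the equality $h=lv$ through the recurrence of a cocycle of mean zero. One consequence is the strict inequality for finitely supported admissible walks on mapping class groups (Corollary \ref{MCG}).

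Next we ask whether a finitely supported walk can attain the equality. For real hyperbolic spaces, the singularity conjecture of Kaimanovich and Le Prince \cite{KL} predicts that the harmonic measure of such a walk on a discrete group is singular.

\begin{theorem}\label{thm3}
Let $q\ge2$, and let $\mu$ be a finitely supported probability measure whose support generates a non-elementary discrete group of isometries of $\Hb^q$. Then $h<(q-1)l$, and the harmonic measure is singular with respect to Lebesgue measure.
\end{theorem}

The case $q=2$ is due to B\'enard \cite{Ben} and, for admissible measures, independently to Kosenko and Tiozzo \cite{KT}. For non-uniform lattices see \cite{GT}. Bogachev treated admissible measures on cocompact lattices which contain a convex cocompact codimension-one subgroup, in particular on all cocompact lattices for $q=3$ \cite{Bog}. Sakamoto proved an analogue for Poisson--Voronoi tessellations \cite{Sak}. Our proof in Section \ref{RH} follows the scheme of \cite{KT} and the von Neumann dimension argument of \cite{Bog}. The new steps are to average over all hyperplanes, so that no subgroup is needed, and to use Theorem \ref{thm2} in place of the Martin boundary.

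For a word metric on a hyperbolic group which is not virtually free, Gou\"ezel, Math\'eus and Maucourant proved that $h<lv$ for finitely supported non-elementary measures which are symmetric or admissible. They asked whether their theorem holds for all non-symmetric measures \cite[Section 1]{GMM}. It does not.

\begin{theorem}\label{thm4}
There exist a hyperbolic group which is not virtually free, a word metric on it, and a finitely supported non-elementary probability measure with $h=lv>0$.
\end{theorem}

The group, constructed in Section \ref{EX}, has torsion and infinitely many ends. We do not know whether there are one-ended or torsion-free examples. We also leave open whether the factor $|x|$ can be dropped from (\ref{moment}), and our proof of Theorem \ref{thm3} does not cover the other symmetric spaces.

The paper is arranged as follows. Section \ref{P} collects facts on contracting elements and random walks. Section \ref{GF} deals with the Green function, Section \ref{HM} with the harmonic measure, and Section \ref{RH} with real hyperbolic spaces. Section \ref{EX} contains the examples.

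\begin{notation}
The letters $C$ and $c$ stand for positive constants which may vary between occurrences. For functions or measures, $f\asymp g$ means $cg\le f\le Cg$. We write $g$ for $go$ wherever a point of $X$ is expected, and $[x,y]$ for any geodesic from $x$ to $y$. The push-forward of a measure $\rho$ by $g$ is $g\rho$.
\end{notation}

\section{Preliminary}\label{P}

\subsection{Contracting elements}

\begin{definition}\label{def}
An element $\g\in\G$ is {\it contracting} if there are a map $p:X\to\Z$ and an integer $\ka\ge1$ such that for all $x,y\in X$:
\begin{itemize}
\item[(C1)] $p(o)=0$, $p(\g x)=p(x)+1$ and $|p(x)-p(y)|\le\ka(d(x,y)+1)$;
\item[(C2)] if $j\in\Z$ and $p(x)+\ka\le j\le p(y)-\ka$, then every $[x,y]$ passes within $\ka$ of $\g^j$.
\end{itemize}
The measure $\mu$ is {\it non-elementary} if the semigroup $\G_\mu$ generated by its support contains a contracting element $\g$ and an element $b$ with $b^{-1}\langle\g\rangle b\cap\langle\g\rangle=\{1\}$.
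\end{definition}

Strongly contracting elements in the usual sense satisfy (C1) and (C2), with $\g^{p(x)}o$ an equivariantly chosen nearest point to $x$ in $\langle\g\rangle o$; see \cite[Section 2]{ACT}. Examples are loxodromic isometries of hyperbolic spaces and pseudo-Anosov classes acting on Teichm\"uller space \cite{Min}. If $X$ is hyperbolic, then $\mu$ is non-elementary exactly when its support generates a non-elementary subgroup.

We fix such $\mu,\g,b,p,\ka$, with $\mu$ of finite first moment, until the end of Section \ref{HM}. The lemmas of this section are variants of known facts (compare \cite{Cou}, \cite{Sis} and \cite{Yan}); we prove them in the form that we need. First, for every $z\in[x,y]$,
\begin{equation}\label{convex}
\min\{p(x),p(y)\}-C\le p(z)\le\max\{p(x),p(y)\}+C.
\end{equation}
Indeed, let $j=\max\{p(x),p(y)\}+\ka$. If $p(z)\ge j+\ka$, then both $[x,z]$ and $[z,y]$ pass within $\ka$ of $\g^j$. Hence $d(z,\g^j)\le3\ka$, and (C1) applies. The lower bound is symmetric.

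For a large integer $R\ge4\ka$, define the following subsets of $\G$:
$$
V^-=\{p\le-4\ka\},\quad W=\{p\ge4\ka\},\quad V=\{p\ge R\},\quad \A=\{g\mid g^{-1}\in V^-\}.
$$
For $g\in\A$, the sets $gV\subset gW$ serve as a shadow and an enlarged shadow.

\begin{lemma}\label{shadow}
One can choose $R$ so that the following hold.
\begin{itemize}
\item[(1)] If $g\in\A$ and $y\in gW$, then $|y|\ge|g|+d(g,y)-2\ka$.
\item[(2)] For all $y\in\G$ and $t,T\ge0$, at most $C(1+T)$ elements $g\in\A$ satisfy $y\in gW$ and $t\le|g|\le t+T$.
\item[(3)] If $g,g'\in\A$, $|g|\le|g'|$ and $gV\cap g'V\ne\emptyset$, then $g'V\subset gW$.
\end{itemize}
\end{lemma}

\begin{proof}
If $g\in\A$ and $y\in gW$, then $[o,y]$ passes within $\ka$ of $g$ by (C2). This gives (1), and also (2) since the action is proper.

For (3), let $i>0$ be a large integer. Choose $j\ge\max\{i,4\ka\}$ with $|\g^j|\ge|\g^i|+4\ka$, and put $R=j+\ka$. Let $y\in gV\cap g'V$ and $y'\in g'V$. A geodesic $[o,y]$ contains points $z$ and $z'$ within $\ka$ of $g\g^i$ and $g'\g^j$, respectively. By (1),
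$$
d(o,z')\ge|g'|+|\g^j|-3\ka\ge|g|+|\g^i|+\ka\ge d(o,z).
$$
Thus $z$ lies between $o$ and $z'$. Since $p(g^{-1})<0$ and $p(g^{-1}z)\ge i-C$, we get $p(g^{-1}z')\ge i-C$ from (\ref{convex}). A geodesic $[o,y']$ passes within $2\ka$ of $z'$, so in the same way $p(g^{-1}y')\ge i-C$. The constants do not depend on $i$, and hence $y'\in gW$ if $i$ is large.
\end{proof}

Call $x\in\G$ {\it straight} if $x\in V$, $xV\subset V$ and $x^{-1}V^-\subset V^-$. In that case
\begin{equation}\label{straight}
gx\in\A\quad\text{and}\quad|gx|\ge|g|+|x|-2\ka\qquad\text{for all }g\in\A.
\end{equation}

\begin{lemma}\label{extension}
\begin{itemize}
\item[(1)] The function $\min\{|p(y)|,|p(by)|\}$ is bounded on $\G$.
\item[(2)] For every $K$ there is a finite set $B_K\subset\G_\mu$ such that every $y\in\G$ admits $a,a'\in B_K$ with $p(ay)\ge K$ and $p(a'^{-1}y)\le-K$.
\item[(3)] There is a finite set $B\subset\G_\mu$ such that, for all but finitely many $x\in\G$, some $axa'$ with $a,a'\in B$ is straight.
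\end{itemize}
\end{lemma}

\begin{proof}
(1) Otherwise there is a sequence $y_n$ along which each of $p(y_n)$ and $p(by_n)$ tends to $+\infty$ or to $-\infty$. Let $|i|$ be large, with $i$ of the sign of $p(by_n)$. For large $n$, the geodesic $[o,y_n]$ passes within $\ka$ of $b^{-1}\g^i$. By (C2), arbitrarily long initial segments of these geodesics stay in a fixed neighbourhood of $\langle\g\rangle o$. Hence $|\g^{-j(i)}b^{-1}\g^i|\le C$ for some $j(i)$. By properness two of these elements coincide, contradicting the choice of $b$.

(2) Let $n$ be large. If $|p(y)|$ is at most the bound in (1), take $a=a'=\g^n$. Otherwise $|p(by)|$ and $|p(b^{-1}y)|$ are at most that bound, and we take $a=\g^nb$ and $a'=b\g^n$.

(3) Let $K\ge R+2\ka$ and $B=B_{K+2\ka}$. Choose $a$ with $p(ax)\ge K+2\ka$, and then $a'$ so that $z=axa'$ satisfies $p(z^{-1})\le-K$. If $p(z)<K$, then $[z,ax]$, which has length $|a'|$, passes within $\ka$ of $\g^{K+\ka}$. This happens for finitely many $x$ only, so assume $p(z)\ge K$.

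If $y\in V$ and $zy\notin V$, then $z[o,y]$ passes within $\ka$ of $\g^{R+\ka}$. So $z^{-1}$ is within bounded distance of $[o,y]$, and $p(z^{-1})\ge-C$ by (\ref{convex}). Likewise, if $y\in V^-$ and $z^{-1}y\notin V^-$, then $z^{-1}[o,y]$ passes within $\ka$ of $\g^{-5\ka}$, and $p(z)\le C$. The constants do not depend on $K$, so both cases are excluded for large $K$.
\end{proof}

By (1), the sets $U=\{|p|>K\}$ and $b^{-1}U$ are disjoint for large $K$. By ping-pong, $\g^n$ and $b^{-1}\g^nb$ generate a free group of rank two for $n>2K$. Thus the support of $\mu$ generates a non-amenable group. In particular the walk is transient and $h>0$, whence $l>0$ and $v>0$.

\subsection{Volume growth}

For $s>v$, let
$$
P(s)=\sum_{x\in\G}e^{-s|x|},\qquad m_s=\frac1{P(s)}\sum_{x\in\G}e^{-s|x|}\delta_x.
$$
For $E\subset\G$, let $m(E)$ be the limit of $m_{v+1/n}(E)$ along a fixed non-principal ultrafilter. This is a finitely additive version of the Patterson--Sullivan measure. The triangle inequality and Lemma \ref{shadow} (1) give
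\begin{equation}\label{PS}
m(gE)\ge e^{-v|g|}m(E)\quad(g\in\G),\qquad m(gW)\le Ce^{-v|g|}\quad(g\in\A).
\end{equation}
Finitely many translates of $V$ cover $\G$ by Lemma \ref{extension} (2), so $m(V)>0$. By Lemma \ref{shadow} (2), the sum of $m(gV)$ over $g\in\A$ with $|g|\le T$ is at most $C(1+T)$. Every element is moved into $\A$ by right multiplication by an element of $B_{4\ka}$. Therefore
\begin{equation}\label{growth}
\sum_{|x|\le T}e^{-v|x|}\le C(1+T).
\end{equation}

\subsection{Random walks on groups}

Let $(\Omega,\Pr)=(\G,\mu)^{\Z}$, with coordinates $\omega_n$ and ergodic shift $\sigma$. Define $x_0=1$ and $x_n=x_{n-1}\omega_n$ for all $n\in\Z$, so that $x_n\circ\sigma^k=x_k^{-1}x_{k+n}$. The past $(x_{-n})_{n\ge0}$ is a random walk with the reflected law $\check\mu(x)=\mu(x^{-1})$, independent of the future. Let $F(x,y)=G(x,y)/G(1,1)$ be the probability of ever reaching $y$ from $x$; then $F(x,z)\ge F(x,y)F(y,z)$. We write $S_nf=\sum_{i<n}f\circ\sigma^i$.

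We use the following facts from entropy theory (\cite{KV}, \cite{Kai}). Almost surely $-\frac1n\log\mu^{*n}(x_n)\to h$. If $\zeta$ denotes the limit of the walk in the Poisson boundary and $\nu_P$ its law, then
$$
\psi=\log\frac{d(x_1\nu_P)}{d\nu_P}(\zeta)
$$
is integrable with mean $h$, and $S_n\psi=\log\frac{d(x_n\nu_P)}{d\nu_P}(\zeta)$. The strong Markov property gives $F(1,x)\,x\nu_P\le\nu_P$, and thus
\begin{equation}\label{Poisson}
F(1,x_n)\le e^{-S_n\psi}.
\end{equation}

\begin{theorem}[Atkinson \cite{Atk}]\label{Atk}
Let $f\in L^1(\Omega)$ have mean zero, and let $\Pr(\Omega_0)>0$. For almost every $\omega\in\Omega_0$, there are infinitely many $n\ge1$ with $\sigma^n\omega\in\Omega_0$ and $|S_nf(\omega)|<1$.
\end{theorem}

The next lemma is an instance of Kingman's decomposition \cite{Kin}.

\begin{lemma}\label{Busemann}
There is $\beta\in L^1(\Omega)$ with mean $l$ such that, almost surely, $S_n\beta\ge\liminf_{k\to\infty}(|x_k|-d(x_n,x_k))$ for all $n\ge1$.
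\end{lemma}

\begin{proof}
The functions $\beta_N=\frac1N\sum_{k=1}^N(|x_k|-d(x_1,x_k))$ are dominated by $|x_1|$ and have mean $\E|x_N|/N$. Let $\beta$ be a weak limit in $L^1$ of a subsequence. For fixed $n$, the difference between $S_n\beta_N$ and $\frac1N\sum_{k=1}^N(|x_k|-d(x_n,x_k))$ tends to $0$ in $L^1$. The latter functions are dominated by $|x_n|$. Integrate over an arbitrary event and apply Fatou's lemma.
\end{proof}

We say that the walk {\it ends in} $E\subset\G$ if $x_n\in E$ for all large $n$, and we denote the probability of this by $\pi(E)$.

\begin{lemma}\label{ends}
We have $\pi(V)>0$, and the past ends in $V^-$ with positive probability.
\end{lemma}

\begin{proof}
An ultralimit of Ces\`aro averages of the $\mu^{*n}$ is a finitely additive probability $\lambda$ on $\G$ with $\lambda(E)=\sum_a\mu(a)\lambda(a^{-1}E)$. Let $E_g$ be the set of $y$ such that exactly one of $p(g)$ and $p(gy)$ is positive. We claim that $s=\limsup_{|p(g)|\to\infty}\lambda(E_g)$ is zero.

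Suppose that $s>0$, and take a sequence $g_i$ realising it. For fixed $a$, we have $|p(g_ia)|\to\infty$ and eventually $E_{g_ia}=a^{-1}E_{g_i}$. By stationarity and the maximality of $s$, the sequence $g_ia$ also realises $s$ for every $a\in\G_\mu$. Pick $y_i\in E_{g_i}$. Passing to a subsequence and replacing $(g_i,y_i)$ by $(g_ib,b^{-1}y_i)$ if necessary, we may assume that $|p(y_i)|\le K$, by Lemma \ref{extension} (1).

If $y\in E_{g_i}$ and $|p(y)|\ge K'=K+2\ka$, then $g_i[y_i,y]$ passes within bounded distance of $g_i$, and (\ref{convex}) bounds $|p(g_i)|$. Hence $|p|<K'$ on $E_{g_i}$ for large $i$. The sets $\g^{-2K'j}E_{g_i}$, $j\ge1$, are then disjoint, and each has measure tending to $s$. This contradiction proves the claim.

The function $u(g)=\lambda\{y\mid p(gy)\le0\}$ is harmonic. By the claim, $u\ge1/2$ on some set $\{p\le-K\}$, and $u(\g^j)\le1/4$ for some $j$. Doob's inequality for $u(\g^jx_n)$ gives $\Pr(\inf_{n\ge0}p(x_n)>-K-j)\ge1/2$. Every positive power of $\g$ is reached with positive probability, so $\pi(V)>0$. For the past, use $\check\mu,\g^{-1},b^{-1}$ and $-p$.
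\end{proof}

\section{Green function}\label{GF}

\subsection{A maximal inequality}

The Ancona inequality would give $\pi(gW)\le CG(1,g)$ for every $g\in\A$. We show that this holds with a uniform constant for $g=x_{-n}^{-1}$, on an event of positive probability. The first lemma uses the reversal of time at a last exit, a classical device in Martin boundary theory (\cite{Hun}; see also \cite{Nai}).

\begin{lemma}\label{maximal}
Let $u\ge0$ be $\mu$-harmonic and $r_n=u(x_{-n})/G(x_{-n},1)$. Almost surely, $\liminf r_n<\infty$ implies $\sup r_n<\infty$.
\end{lemma}

\begin{proof}
Let $0<M<M'$ and $Y=\{u>M'G(\cdot,1)\}$, and let $Z$ be a finite subset of $\{u\le MG(\cdot,1)\}$. Denote by $G(z,1;Y)$ the total $\mu$-weight of the paths from $z$ to $1$ which meet $Y$. Decomposing at the first visit to $Y$ and using optional stopping, we get
$$
G(z,1;Y)\le u(z)/M'\le(M/M')G(z,1)\qquad(z\in Z).
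$$
Let $e(z)$ be the probability that the $\check\mu$-walk from $z$ never returns to $Z$. The probability that the past visits $Y$ before its last visit to $Z$ equals
$$
\sum_{z\in Z}G(z,1;Y)e(z)\le\frac M{M'}\sum_{z\in Z}G(z,1)e(z)\le\frac M{M'}.
$$
Letting $Z$ increase, we obtain $\Pr(\liminf r_n<M,\ \sup r_n>M')\le M/M'$. Now let $M'\to\infty$.
\end{proof}

\begin{lemma}\label{weakAncona}
There are $M$ and $n_0$ such that, with positive probability, every $g=x_{-n}^{-1}$ with $n\ge n_0$ satisfies $g\in\A$ and $\pi(gW)\le MG(1,g)$.
\end{lemma}

\begin{proof}
Let $Y_M=\{g\in\A\mid\pi(gW)>MG(1,g)\}$. Finitely many sets in which the walk ends have a common point. So by Lemma \ref{shadow} (2), the sum of $\pi(gW)$ over $g\in\A$ with $|g|\le2lN$ is at most $CN$. Therefore
$$
\sum_{n=1}^N\Pr(x_n\in Y_M)\le\sum_{n=1}^N\Pr(|x_n|>2lN)+\sum_{g\in Y_M,\,|g|\le2lN}G(1,g)\le o(N)+\frac{CN}M.
$$
Since $x_{-n}^{-1}$ has the law of $x_n$, the probability that $x_{-n}^{-1}\in Y_M$ for all large $n$ is at most $C/M$. Take $M$ large. By Lemma \ref{ends}, with positive probability $x_{-n}^{-1}$ lies in $\A$ for all large $n$ and outside $Y_M$ infinitely often. Apply Lemma \ref{maximal} to the harmonic function $u(z)=\pi(z^{-1}W)$, and increase $M$.
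\end{proof}

\subsection{Upper bound}

\begin{proposition}\label{light}
Suppose that $h=lv$. There are $C_0,c_0>0$ such that, with probability at least $c_0$, the walk ends in $gV$ for infinitely many $g$ in
$$
\mathcal L=\{g\in\A\mid\pi(gW)\le C_0e^{-v|g|}\}.
$$
\end{proposition}

\begin{proof}
Let $\Omega_0$ be the event that the past is as in Lemma \ref{weakAncona} and the walk ends in $V$. By independence, $c_0=\Pr(\Omega_0)>0$. The function $f=\psi-v\beta$ has mean $h-lv=0$. By Theorem \ref{Atk}, for almost every $\omega\in\Omega_0$ there are infinitely many $n\ge n_0$ with $\sigma^n\omega\in\Omega_0$ and $S_nf>-1$.

Fix such an $n$ and put $g=x_n$. Since $x_{-n}\circ\sigma^n=g^{-1}$, we have $g\in\A$ and $\pi(gW)\le MG(1,g)$, and the walk ends in $gV$. Lemmas \ref{shadow} (1) and \ref{Busemann} give $S_n\beta\ge|g|-2\ka$. By (\ref{Poisson}),
$$
F(1,g)\le e^{1-vS_n\beta}\le e^{1+2\ka v}e^{-v|g|}.
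$$
Thus $g\in\mathcal L$ with $C_0=MG(1,1)e^{1+2\ka v}$. By transience, infinitely many of these $g$ are distinct.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} (1)]
If $G(1,x)\le Ce^{-v|x|}$, then $-\log\mu^{*n}(x)\ge v|x|-\log C$, and hence $h\ge lv$.

Conversely, suppose that $h=lv$. By Lemma \ref{extension} (3) and the inequality $F(1,axa')\ge F(1,a)F(1,x)F(1,a')$, it suffices to bound $F(1,x)$ for straight $x$. We compare the frequencies with which $x$ occurs for the walk and for $m$. No constant below depends on $x$.

By Lemma \ref{ends} and a decomposition at the last visit to $1$, there is $n_1$ such that the event
$$
x_{-n}\ne1\ \text{ for all }n\ge1,\qquad x_{-n}\in V^-\ \text{ for all }n\ge n_1
$$
has probability $c_1>0$. Let $\Omega_x$ be its intersection with the event that the walk ends in $xV$. Then $\Pr(\Omega_x)\ge2\delta$, where $\delta=c_1\pi(V)F(1,x)/2$; we may assume that $\delta>0$. If $n\ge n_1$ and $\sigma^n\omega\in\Omega_x$, then $x_n$ lies in $\A$, it is visited for the first time, and the walk ends in $x_nxV$.

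Let $\A_N=\{g\in\A\mid|g|\le2lN\}$. By the ergodic theorem we can fix $N$ so large that, with probability at least $1-c_0/2$, the walk ends in $gxV$ for at least $\delta N$ elements $g\in\A_N$. Let $Y$ be the set of points which lie in $gxW$ for at least $\delta N$ elements $g\in\A_N$. By (\ref{straight}), (\ref{PS}) and (\ref{growth}),
\begin{equation}\label{mY}
m(Y)\le\frac1{\delta N}\sum_{g\in\A_N}m(gxW)\le\frac C\delta e^{-v|x|}.
\end{equation}

On the other hand, suppose that the walk ends both in $gxV$ and in $g'V$, where $g\in\A_N$, $g'\in\A$ and $|g'|\ge2lN+|x|$. Then $g'V\subset gxW$ by Lemma \ref{shadow} (3). Hence, by Proposition \ref{light}, with probability at least $c_0/2$ the walk ends in $g'V$ for some $g'$ in $\mathcal L'=\{g'\in\mathcal L\mid g'V\subset Y\}$.

Go through $\mathcal L'$ in order of non-decreasing length, and keep $g'$ if $g'V$ is disjoint from the sets kept before. We obtain elements $g_i$ such that the $g_iV$ are disjoint. By Lemma \ref{shadow} (3), every $g'V$ with $g'\in\mathcal L'$ lies in some $g_iW$. Thus
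$$
\frac{c_0}2\le\sum_i\pi(g_iW)\le C_0\sum_ie^{-v|g_i|}\le C\sum_im(g_iV)\le Cm(Y).
$$
The last step needs only finite additivity. With (\ref{mY}), this yields $\delta\le Ce^{-v|x|}$.
\end{proof}

\subsection{Lower bound}

Suppose now that $\mu$ is admissible, that (\ref{moment}) holds, and that $h=lv$. Put $\hG(x,y)=G(x,y)e^{vd(x,y)}$; we have just shown that $\hG$ is bounded. Admissibility gives the Harnack inequality $\hG(xa,y)\asymp\hG(x,y)\asymp\hG(x,ya)$, with constants depending only on $a$.

\begin{lemma}\label{cut}
For every $\delta>0$ there is $\delta'>0$ such that, if $z\in V^-$, $w\in W$ and $\hG(z,w)\ge\delta$, then $\hG(z,1)\ge\delta'$ and $\hG(1,w)\ge\delta'$.
\end{lemma}

\begin{proof}
Every path from $z$ to $w$ has a step from some $y$ to some $y'$ with $p(y)<0\le p(y')$. Summing over such pairs and using $d(z,w)\le|z|+|w|$, we get
$$
\hG(z,w)\le\sum_{y,y'}c(y,y')\hG(z,y)\hG(y',w),
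$$
where $c(y,y')=\mu(y^{-1}y')e^{v(|z|-d(z,y))}e^{v(|w|-d(y',w))}$. We bound these coefficients by a summable family independent of $z$ and $w$.

If $p(y)\ge-2\ka$ and $p(y')\le2\ka$, then $[z,y]$ and $[y',w]$ pass within bounded distance of $o$ by (C2). So $c(y,y')\le C\mu(y^{-1}y')e^{-v|y|-v|y'|}$. By the Cauchy--Schwarz inequality, these bounds add up to at most $CP(2v)<\infty$.

Otherwise $[y,y']$ passes within bounded distance of $o$. Given $x=y^{-1}y'$, there are then at most $C(1+|x|)$ choices of $y$, and
$$
c(y,y')\le\mu(x)e^{v|y|+v|y'|}\le C\mu(x)e^{v|x|}.
$$
These bounds are summable by (\ref{moment}).

Since $\hG$ is bounded, a finite set of pairs depending only on $\delta$ contributes at least $\delta/2$ to the sum. The Harnack inequality gives $\delta/2\le C_\delta\hG(z,1)\hG(1,w)$, and both factors are bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} (2)]
Only the lower bound remains. Since $|x_n|/n\to l$, we have $\sum_{|y|\le T}G(1,y)\ge cT$ for large $T$. By (\ref{growth}), the sum of $e^{-v|y|}$ over $\{y\mid\hG(1,y)\ge\delta\}$ diverges for small $\delta$. By Lemma \ref{extension} (2) and the Harnack inequality, after decreasing $\delta$ the same is true for
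$$
Z=\{y\in\A\mid\hG(1,y\g^R)\ge\delta\}.
$$

Let $x$ be straight. By (\ref{PS}), $\sum_{y\in Z}m(yxV)=\infty$. So there are points lying in arbitrarily many of the sets $yxV\subset yV$, $y\in Z$. By Lemma \ref{shadow} (2), we find $y,y'\in Z$ with $|y'|\ge|y|+|x|$ and $yxV\cap y'V\ne\emptyset$. Lemma \ref{shadow} (3) gives $y'\g^R\in y'V\subset yxW$.

Lemma \ref{cut} with $z=(yx)^{-1}$ and $w=(yx)^{-1}y'\g^R$ yields $\hG(1,yx)\ge\delta'$. A second application, with $z=y^{-1}$ and $w=x$, yields $\hG(1,x)\ge\delta''$, where $\delta''$ does not depend on $x$. Lemma \ref{extension} (3) and the Harnack inequality extend the bound to all $x$.
\end{proof}

\begin{corollary}\label{MCG}
Let $\mu$ be finitely supported, admissible and non-elementary. If the orbit map $\G\to X$ is not a quasi-isometric embedding, then $h<lv$.
\end{corollary}

\begin{proof}
Let $\|\cdot\|$ be a word norm. By non-amenability, $\sup_x\mu^{*n}(x)$ decays exponentially, so $G(1,x)\le Ce^{-c\|x\|}$. If $h=lv$, then Theorem \ref{thm2} (2) gives $v|x|\ge c\|x\|-C$.
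\end{proof}

This applies to the action on Teichm\"uller space of every finitely generated non-elementary group of mapping classes which contains a multitwist. Indeed $v<\infty$ by \cite{ABEM}, and the powers of a multitwist have logarithmic displacement and linear word length \cite{FLM}. Proposition \ref{singular} below then gives singularity with respect to conformal measures. Compare \cite{Gad} for the Lebesgue class, and \cite{KZ} for relatively hyperbolic subgroups.

\section{Harmonic measure}\label{HM}

Assume that $X$ is proper. Let $\overline X$ be its horofunction compactification, or its Gromov compactification if $X$ is hyperbolic. A probability measure $\rho$ on the boundary is {\it quasi-conformal of exponent} $s$ if $\frac{d(g\rho)}{d\rho}(\xi)\asymp e^{-sb_\xi(g,o)}$ uniformly in $g$ and almost every $\xi$, where $b_\xi(x,y)=\limsup_{z\to\xi}(d(x,z)-d(y,z))$.

\begin{proposition}\label{singular}
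Let $\rho$ be quasi-conformal of exponent $s$, and suppose that $h<ls$. Then there is a $\rho$-null Borel set which almost surely contains all accumulation points of the walk.
\end{proposition}

\begin{proof}
Take $t>0$ with $h+t<(l-t)s$, and let
$$
Z=\bigcup_{n\ge1}\{g\mid\mu^{*n}(g)\ge e^{-n(h+t)},\ |g|\ge n(l-t)\}.
$$
Then $\sum_{g\in Z}e^{-s|g|}<\infty$, and the walk almost surely ends in $Z$. Let $\overline V$ be the closure of $Vo$ in $\overline X$. For $g\in\A$ and boundary points $\xi\in\overline V$, Lemma \ref{shadow} (1) gives $b_\xi(g^{-1},o)\ge|g|-C$. Hence $\rho(g\overline V)\le Ce^{-s|g|}$. By the Borel--Cantelli lemma, the points lying in $g\overline V$ for infinitely many $g\in Z\cap\A$ form a $\rho$-null set. By Lemma \ref{ends} and ergodicity, almost surely there are infinitely many $n$ such that $x_n\in\A$ and the walk ends in $x_nV$. The claim follows.
\end{proof}

\begin{proposition}\label{density}
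Suppose that $h=lv$ and that the walk converges almost surely in $\overline X$ to a point with law $\nu$. Then $P(v+t)\asymp1/t$ as $t\downarrow0$, and $\nu\le C\rho$ for every weak limit point $\rho$ of $m_s$ on $\overline X$ as $s\downarrow v$. If $G(1,x)\asymp e^{-v|x|}$, then $\nu\asymp\rho$.
\end{proposition}

\begin{proof}
Let $N_T$ be the number of $n\ge0$ with $|x_n|\le T$. By Theorem \ref{thm2} (1) and (\ref{growth}), $\E N_T\le C(1+T)$. The Markov property then gives $\E N_T^2\le2\,\E N_T\,\E N_{2T}\le C(1+T)^2$.

For continuous $f\ge0$ and $0<t\le1$, put $Z_t=t\sum_{n\ge0}e^{-t|x_n|}f(x_n)$. Almost surely $Z_t\to f(\lim x_n)/l$ as $t\downarrow0$. Moreover $Z_t\le\|f\|_\infty t^2\int_0^\infty N_Te^{-tT}dT$, which is bounded in $L^2$. Taking expectations, we obtain
$$
\frac1l\int f\,d\nu=\lim_{t\downarrow0}\ tP(v+t)\int G(1,x)e^{v|x|}f(x)\,dm_{v+t}(x).
$$
The factor $tP(v+t)$ is bounded above by (\ref{growth}). The case $f=1$ shows that it is bounded below. All the assertions follow.
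\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $X$ be the Cayley graph. The walk converges to the boundary, and $\nu$ is the unique $\mu$-stationary probability measure there \cite{Kai}. By Coornaert's results \cite{Coo}, the limit points of $m_s$ are quasi-conformal of exponent $v$ and comparable with $\Hc^D$, and $\Hc^D$ is ergodic under $\G$.

So (1) follows from Propositions \ref{singular} and \ref{density}, and (3) follows from these and Theorem \ref{thm2} (2). If $\mu$ is admissible, then $\nu$ is quasi-invariant. When $h=lv$, the set where $d\nu/d\Hc^D>0$ is therefore invariant modulo null sets, and it has full measure by ergodicity. This proves (2).
\end{proof}

\section{Real hyperbolic spaces}\label{RH}

In this section we prove Theorem \ref{thm3}. Let $\G$ be the group generated by the support of $\mu$, and $\lambda$ the visual measure at $o$, which is conformal of exponent $q-1$. By Proposition \ref{singular}, it suffices to show that $h<(q-1)l$.

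Suppose the contrary. Since $v\le q-1$, we have $v=q-1$ and $h=lv$, both for $\mu$ and for $\check\mu$. By Proposition \ref{density}, the Poincar\'e series diverges at $q-1$. In this situation, the Hopf--Tsuji--Sullivan theorem states that $\lambda$ is the only conformal probability measure of exponent $q-1$, and that $\lambda\otimes\lambda$ is ergodic under $\G$ (\cite{Sul}, \cite[Chapitre 1]{Rob}). So the harmonic measures of $\mu$ and $\check\mu$ satisfy
\begin{equation}\label{bdd}
\nu\le C\lambda,\qquad\check\nu\le C\lambda.
\end{equation}

We recall the classical measure on paths modulo time. Give the set of paths $y_n=gx_n$, $n\in\Z$, the product $\widetilde\Pr$ of the counting measure in $g\in\G$ and $\Pr$. It is invariant under $\G$ and under the time shift. A {\it clock} on a shift-invariant set $E$ is a measurable function $\tau:E\to\Z$ which decreases by one under the shift. Put $Q(E)=\widetilde\Pr(E\cap\{\tau=0\})$. This does not depend on the clock: sum the identity $\widetilde\Pr(\tau=0,\tau'=j)=\widetilde\Pr(\tau=-j,\tau'=0)$ over $j$. The first time at which $|y_n|$ is minimal is a clock defined almost everywhere. Hence $Q$ is a non-zero $\G$-invariant measure on the shift-invariant sets.

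Let $\Lambda$ be the image of $Q$ under the map sending a path to its two limit points. Then $\Lambda\le\sum_gg\check\nu\otimes g\nu$, so $\Lambda$ is absolutely continuous. Its density with respect to the invariant Liouville measure is constant by ergodicity. That is, in any stereographic coordinates in $\R^v$,
\begin{equation}\label{Liouville}
d\Lambda=c_\Lambda|\xi-\eta|^{-2v}\,d\xi\,d\eta,\qquad0<c_\Lambda\le\infty.
\end{equation}

Let $\Pi$ be an oriented hyperplane, $\Pi^+$ its closed positive half-space, and $D^\pm$ the two open discs at infinity. We identify $D^+$ with $\Pi$ along the rays orthogonal to $\Pi$, and give it the volume of $\Pi$. With $r=\max\{|x|\mid\mu(x)>0\}$, let
$$
A_\Pi=\{a\in\G\mid ao\in\Pi^+,\ d(ao,\Pi)\le r\}.
$$

\begin{lemma}\label{injective}
The formula $(T_\Pi f)(a)=\int_{D^+}f\,d(a\nu)$ defines a bounded injective operator from $L^2(\Pi)$ to $\ell^2(A_\Pi)$.
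\end{lemma}

\begin{proof}
Let $k_a$ be the density of $a\nu$ on $D^+$ with respect to the volume, and let $\eta\in D^+$ correspond to $x\in\Pi$. By homogeneity, the density at $\eta$ of the visual measure seen from $x$ is a constant. Hence (\ref{bdd}) gives
$$
k_a(x)\le Ce^{-vb_\eta(a,x)}\le Ce^{-vd(a,x)}\qquad(a\in A_\Pi),
$$
because $ao$ is within $r$ of $\Pi$ and the ray from $x$ to $\eta$ is orthogonal to $\Pi$. Since $\Pi$ has dimension $v$, at most $C(1+t)e^{(v-1)t}$ elements of $A_\Pi$ are within distance $t$ of $x$. Thus $\sum_ak_a\le C$. As $\int k_a\le1$, the Cauchy--Schwarz inequality shows that $T_\Pi$ is bounded.

For paths going from $D^-$ to $D^+$, the first time in $\Pi^+$ is a clock, and the position at that time is in $A_\Pi$. Since the past and the future are independent,
$$
\Lambda|_{D^-\times D^+}=\sum_{a\in A_\Pi}\alpha_a\otimes(a\nu)|_{D^+}
$$
for some measures $\alpha_a$ on $D^-$ of mass at most one. In particular $\Lambda(D^-\times E)\le C\,{\rm vol}(E)$ for $E\subset D^+$, so $c_\Lambda<\infty$.

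Suppose that $T_\Pi f=0$. Choose coordinates in which $D^+$ is the unit ball. The volume dominates a multiple of $d\eta$, so $f\in L^1(d\eta)$. For every compact $E\subset\R^v$ disjoint from the closed ball, $f(\eta)$ is $\Lambda$-integrable on $E\times D^+$, and its integral is zero by the last display. By (\ref{Liouville}),
$$
\int_{D^+}f(\eta)|\xi-\eta|^{-2v}\,d\eta=0\qquad\text{for }|\xi|>1.
$$
We have $\Delta|\xi|^{-s}=s(s+2-v)|\xi|^{-s-2}$, so the same holds with all exponents $-2v-2j$, $j\ge0$. By the Weierstrass theorem, $\int f(\eta)\phi(|\xi-\eta|)\,d\eta=0$ for every continuous $\phi$. Take $\xi=tu$ with $|u|=1$ and $\phi(z)=e^{is(t-z)}$, and let $t\to\infty$. We find that the Fourier transform of $f$ vanishes, so $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Lemma \ref{injective}, the polar part $U_\Pi$ of $T_\Pi$ is an isometry of $L^2(\Pi)$ into $\ell^2(A_\Pi)$. Put $w_{a,\Pi}=U_\Pi^*\delta_a$ for $a\in A_\Pi$, and $w_{a,\Pi}=0$ for the other $a\in\G$. These functions have norm at most one. Let $O\subset\Hb^q$ be an open ball. If $\Pi$ meets $O$, then in terms of Hilbert--Schmidt norms
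\begin{equation}\label{HS}
\sum_a\int_{O\cap\Pi}|w_{a,\Pi}|^2=\|1_OU_\Pi^*\|_{HS}^2=\|U_\Pi1_O\|_{HS}^2=\dim L^2(O\cap\Pi)=\infty.
\end{equation}

Let $d\Pi$ be the invariant Radon measure on the space of oriented hyperplanes. Define measures on $\Hb^q$ by
$$
\theta_a(E)=\int\Big(\int_{E\cap\Pi}|w_{a,\Pi}|^2\Big)d\Pi.
$$
The inner integral is measurable in $\Pi$. Indeed, the hyperplanes can be identified with one another by a Borel choice of isometries, and $U_\Pi$ is the strong limit of $T_\Pi(T_\Pi^*T_\Pi+1/j)^{-1/2}$.

The construction is $\G$-equivariant, so $\theta_a=a\theta_1$. The measure $\theta_1$ is finite, since only the hyperplanes within distance $r$ of $o$ contribute to it. As $\G$ is discrete, the balls $a^{-1}O$ have bounded overlap. Therefore
$$
\sum_a\theta_a(O)=\sum_a\theta_1(a^{-1}O)<\infty.
$$
This contradicts (\ref{HS}), because the hyperplanes meeting $O$ have positive measure.
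\end{proof}

\section{Examples}\label{EX}

\subsection{Sharpness of the moment conditions}

Let $\G$ be the free group on $a,b$ with the standard metric. Then $v=\log3$, and $\Hc^D$ is comparable with the uniform measure $\rho$ on the boundary.

\begin{proposition}\label{ex1}
There is an admissible measure on $\G$, with finite exponential moments of every order $s<v$ and with $h=lv$, whose harmonic measure is not comparable with $\rho$.
\end{proposition}

\begin{proof}
Write each reduced word as $x=a^tw$ with $t\ge0$ maximal, and let $j(t)=\lfloor\sqrt t\rfloor+3$. Let $\mu_0$ be the step law of the simple random walk, and $\mu_1$ the law of its first position with $|w|=j(t)$. There are at most $3^{j(t)}$ such points for a given $t$, and each is hit with probability at most $3^{-t-j(t)}$. So the value $t$ has probability at most $3^{-t}$.

Hence $\mu=(\mu_0+\mu_1)/2$ is admissible and has the stated moments. It has $\rho$ as a stationary measure, so $h=lv$ for $\mu$ and thus for $\check\mu$. We show that $\check\mu$ is the required measure. Suppose that $\check\nu\asymp\rho$.

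The function $u(a^tw)=3^{t-|w|}$ is $\mu_0$-harmonic, hence $\mu$-superharmonic, and $u(ag)=3u(g)$. It is strictly superharmonic at $1$, since $\sum\mu_1(x)u(x)\le\sum_t3^{-j(t)}=1/9$. Define $u^-$ like $u$, with $a^{-1}$ in place of $a$. Let $C_n$ be the cylinder of $a^{-n}$. Unless $g$ begins with $a^{-n}$, we have $3^n(g\rho)(C_n)=\frac34u^-(g)$. So a Banach limit $\phi(g)$ of $3^n(g\check\nu)(C_n)$ satisfies $\phi\asymp u^-$ and $\phi(ag)=\phi(g)/3$.

Fix $g$ and consider the identity
$$
3^n(g\check\nu)(C_n)=\sum_x\mu(x)\,3^n(gx^{-1}\check\nu)(C_n).
$$
The terms for which $gx^{-1}$ does not begin with $a^{-n}$ are at most $C\mu(x)u^-(gx^{-1})$, which is summable by Fatou's lemma. For large $n$, the other terms have $x=a^tw$ with $j(t)\ge n-|g|$. They add up to at most $C3^n3^{-(n-|g|-3)^2}$, which tends to $0$. Therefore $\phi(g)=\sum_x\mu(x)\phi(gx^{-1})$.

The function $\phi u$ is $\langle a\rangle$-invariant. It is summable on $\langle a\rangle\backslash\G$, being of order $9^{-|w|}$ at words $w$ which do not begin with $a^{\pm1}$. Summing over $g\in\langle a\rangle\backslash\G$, we reach the contradiction
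$$
\sum_g\phi(g)u(g)=\sum_{g,x}\mu(x)\phi(gx^{-1})u(g)=\sum_{g,x}\mu(x)\phi(g)u(gx)<\sum_g\phi(g)u(g).\qedhere
$$
\end{proof}

\begin{proposition}\label{ex2}
There is a non-elementary measure on $\G$ with $\mu\{|x|>t\}\le C/t$ whose harmonic measure has dimension $D$ and is singular with respect to $\rho$.
\end{proposition}

\begin{proof}
Choose $k\ge1$ with probability $2^{-k}$, and then a uniformly random reduced word of the form $b^kawa$ with $|w|=2^k$. Its law $\mu$ has the stated tail and infinite first moment. Concatenations of these blocks are reduced and can be decoded from left to right. The sum of $3^{-|x|}$ over all blocks is at most $\sum_k3^{-k-2}<1$, so the infinite concatenations form a $\rho$-null set.

Suppose that the first $n$ letters of the limit point meet $N$ blocks, with parameters $k_1,\dots,k_N$. A given prefix of $w$ of length $i$ has conditional probability at most $\frac32\,3^{-i}$. So the cylinder of length $n$ has $\nu$-measure at most $3^{-n}\prod_{i\le N}3^{k_i+3}$. Almost surely $\sum_{i\le N}k_i=O(N)$ and $N=o(n)$. Hence the lower local dimension of $\nu$ is at least $D$ almost everywhere.
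\end{proof}

\subsection{Proof of Theorem \ref{thm4}}

We use a large finite subgroup to store the state of a geodesic automaton. Let $L$ be the disjoint union of $N$ copies of the graph of the icosahedron, and $\G_0$ the right-angled Coxeter group on $L$. It is a free product of $N$ copies of the reflection group of the compact right-angled dodecahedron in $\Hb^3$. So it is hyperbolic and not virtually free.

Let $K={\rm Aut}(L)$ and $\G=\G_0\rtimes K$, generated by $K\setminus\{1\}$ and all $sk$ with $s$ a vertex and $k\in K$. Then $|yk|=|y|$ for $1\ne y\in\G_0$, so $\G$ and $\G_0$ have the same growth and the same boundary. The group $\G$ acts on $\G_0=\G/K$. Let $m$ be the finitely additive measure of Section \ref{P} for $\G_0$. It is $K$-invariant, and it vanishes on finite sets because $P(v)=\infty$.

For $1\ne y\in\G_0$, the set $I(y)=\{s\mid|sy|<|y|\}$ is a non-empty clique of $L$. If $s\notin I(y)$, then $I(sy)=\{s\}\cup(I(y)\cap{\rm lk}\,s)$, where ${\rm lk}\,s$ is the set of neighbours of $s$. For a function $\phi$ on the non-empty cliques, put
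$$
m_\phi=\sum_T\phi(T)\,m|_{\{I=T\}},\qquad
[\phi]=\Big(\sum_{|T|=1}\phi(T),\ \frac25\sum_{|T|=2}\phi(T),\ \frac35\sum_{|T|=3}\phi(T)\Big).
$$
For $a\in\R_{\ge0}^3$ and a vertex $s$, let $\phi_{a,s}(T)=a(|T|)/|T|$ if $s\in T$, and $0$ otherwise. Let $\tau_{a,s}(T)=\phi_{a,s}(\{s\}\cup(T\cap{\rm lk}\,s))$ if $s\notin T$, and $0$ otherwise. The rule for $I(sy)$ gives
\begin{equation}\label{relations}
m_{\phi_{a,s}}=e^{-v}s\,m_{\tau_{a,s}},\qquad m_{1_T}=e^{-v|T|}\Big(\prod_{s\in T}s\Big)m_{\tau_T}.
\end{equation}
Here $\tau_T$ is the indicator of the cliques which are disjoint from $T$ and have no vertex adjacent to all of $T$. It equals $1$ outside the component of $T$.

In an icosahedron, $s$ lies in five edges and five triangles, so $[\phi_{a,s}]=a$. Count the other cliques according to whether they have $0$, $1$ or $2$ vertices in ${\rm lk}\,s$: there are $(6,5,0)$ vertices, $(10,10,5)$ edges and $(5,5,5)$ triangles. With $\one=(1,1,1)$, this gives $[\tau_{a,s}]=M_Na$, where
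$$
M_Na=12(N-1)\,a(1)\one+\begin{pmatrix}6&5/2&0\\4&2&2/3\\3&3/2&1\end{pmatrix}a.
$$

\begin{lemma}\label{linear}
There is $r$ such that, for all large $N$, there are positive vectors $a_0,\dots,a_r$, bounded in $N$, for which $w=M_Na_0$ has the following properties.
\begin{itemize}
\item[(1)] $w=12N\one+O(1)$ and $M_Na_i=w+a_0+\dots+a_{i-1}$.
\item[(2)] For every clique $T$, the vector $[\tau_T]-w/2$ is a non-negative combination of $a_0,\dots,a_r$.
\end{itemize}
\end{lemma}

\begin{proof}
In the equation $M_Na=y$, take $12(N-1)a(1)$, $a(2)$ and $a(3)$ as unknowns, and subtract the first row from the others. As $N\to\infty$ the system converges to an invertible one, and we find
$$
M_N^{-1}y\to\big(0,\ J^{-1}(y(2)-y(1),\,y(3)-y(1))\big),\qquad J=\begin{pmatrix}-1/2&2/3\\-1&1\end{pmatrix}.
$$
The matrix $J$ has trace $1/2$ and determinant $1/6$. Its eigenvalues are not real, and neither are those of ${\rm Id}+J^{-1}$. So for $0\ne u\in\R^2$ there is $r$ such that $0$ is interior to the convex hull of the points $u_i=({\rm Id}+J^{-1})^iu$, $0\le i\le r$. Scale $u$ so that all their coordinates exceed $-1$.

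Put $a_0=\one+(0,u)$ and $a_i=({\rm Id}+M_N^{-1})^ia_0$. Then (1) holds, and $a_i\to\one+(0,u_i)$. These limits are positive, and $\one$ is interior to the cone which they span. Since $[\tau_T]-w/2=6N\one+O(1)$, we get (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Choose vertices $s_0,\dots,s_r$ and cliques $T_1,T_2,T_3$ with $|T_j|=j$, lying in $r+4$ different components. Define $f=\tau_{a_i,s_i}$ on the component of $s_i$, and $f=2\tau_{T_j}$ on the component of $T_j$. On the remaining components, let $f(T)$ depend only on $|T|$, in such a way that $[f]=w$. These values are $1+O(1/N)$, so they are positive for a large $N$, which we now fix.

Let $\mathcal C$ be the $\G$-invariant cone of finite non-negative combinations of the $gm_f$, $g\in\G$. We show by induction on $i$ that $m_{\phi_{a_i,s}}\in\mathcal C$ for all $s$.

Let $\bar f$ be the average of $f$ over the automorphisms which fix the component of $s_i$ pointwise; then $m_{\bar f}\in\mathcal C$. The function $\tau_{a_i,s_i}-\bar f$ vanishes on that component and depends only on $|T|$ elsewhere. Such a function is determined by its bracket, which here is $a_0+\dots+a_{i-1}$. Hence it equals the average of $\sum_{j<i}\phi_{a_j,s}$ over the vertices $s$ of the other components. By induction, $m_{\tau_{a_i,s_i}}\in\mathcal C$. Now (\ref{relations}) and the transitivity of $K$ on vertices complete the step.

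The same argument for $\tau_{T_j}-\bar f/2$, with the component of $T_j$ and Lemma \ref{linear} (2), shows that $m_{1_T}\in\mathcal C$ for every clique $T$. Substituting into $m_f=\sum_Tf(T)m_{1_T}$, we obtain
$$
m_f=\sum_g\mu(g)\,gm_f
$$
with $\mu\ge0$ finitely supported. Comparing total masses shows that $\mu$ is a probability measure.

For $g$ in its support, $gm_f$ is concentrated on a single set $\{I=T\}$, whereas $m_f$ is not. So some bounded harmonic function $g\mapsto(gm_f)(E)$ is not constant along the walk. Hence $h>0$, and the support of $\mu$ generates a non-elementary subgroup.

Finally, integrating the continuous functions on $\G_0\cup\partial\G_0$ turns $m$ into a limit point of $m_s$, which is comparable with $\Hc^D$. It turns $m_f$ into a non-zero $\mu$-stationary measure bounded by $C\Hc^D$. By uniqueness, the latter is a multiple of $\nu$. Theorem \ref{thm1} (1) gives $h=lv$.
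\end{proof}

\end{document}
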